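# Matrix control problems at large $n$: the convexity threshold, a uniform rate, and the complete $1/n^2$ expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gangbo, Jekel, Nam and Palmer proved that the values of convex stochastic control problems on $n\times n$ matrices converge to a free value function. We extend their theorem to non-convex costs up to a sharp threshold. For smooth costs strictly within the threshold, we prove a polynomial rate that is uniform over all initial matrices. For amplified initial data we prove an expansion to all orders in $1/n^2$. As a corollary, every uniformly convex polynomial multi-matrix model has a complete $1/n^2$ expansion, with no smallness assumption.

## 1. Introduction

### 1.1 The problem

For a tuple $Z$ in a tracial von Neumann algebra, put $\|Z\|^2=\sum_j\tau(Z_j^*Z_j)$, and let $\|Z\|_\infty$ be the largest operator norm of its entries. On matrices, $\tau=\operatorname{tr}$ is the normalized trace.

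Let $\mathcal H_n=M_n(\mathbb C)^d_{sa}$. GUE Brownian motion is $W=B/n$, where $B$ is standard Brownian motion in the Euclidean space $\mathcal H_n$. Let $W^0$ be an independent real Brownian motion, and fix $\beta_C,\beta_F\ge0$. Define
$$V_n(t,x)=\inf_\alpha\mathbb E\Big[\int_t^TL(X_s,\alpha_s)\,ds+g(X_T)\Big],\qquad dX_s=\alpha_s\,ds+\beta_C\mathbf 1\,dW^0_s+\beta_F\,dW_s,\quad X_t=x,$$
where the infimum is over square-integrable adapted controls.

The free value $\overline V(t,x)$ of [1] is obtained by replacing $W$ with a free Brownian motion $S$. The infimum then also runs over all tracial algebras containing $x$, their filtrations, and compatible $S$. It depends only on the law of $x$.

### 1.2 Previous results

The main theorem of [1] states that $V_n(t,x^n)\to\overline V(t,x)$ if $x^n\to x$ in law with bounded operator norms. It assumes that $L$ and $g$ are convex, bounded below, Lipschitz in the state, and continuous in law. It also assumes that $L$ is coercive and equals $c\|\alpha\|^2$ plus an $L^1$-Lipschitz function. (Continuity in law of $g$ is not listed in [1], but it is used there and is forced by the case $t=T$.) The proof uses compactness and gives no rate.

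When $L=\frac12\|\alpha\|^2$, $\beta_C=0$ and $x=0$, the value $V_n$ is the free energy of a multi-matrix model. More is known in this case.

- For convex potentials, convergence is known from work of Guionnet–Shlyakhtenko [2], Dabrowski [3] and Jekel [4].
- Expansions in $1/n^2$ are known for one matrix [5], and for several matrices near the Gaussian potential [6, 7].
- Jekel, Nikitopoulos and Parraud [8] expand expectations to order $K$ when the second derivatives of the perturbation are $O(1/K)$. They call this restriction the main limitation of their work, and say that removing it seems out of reach of their method.
- Without convexity, limits have been described along ultrafilters [9].

### 1.3 New results

Costs are always assumed invariant under trace-preserving embeddings. We use two hypotheses.

**(H1)** Each $f\in\{L,g\}$ satisfies $|f(Z)-f(Z')|\le C(1+\|Z\|+\|Z'\|)\|Z-Z'\|$, and is continuous under convergence in law with bounded operator norms.

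**(H2)** For some $c_0,c_1,c_2\ge0$, the functions
$$L(X,\alpha)+\tfrac{c_1}2\|X\|^2-\tfrac{c_0}2\|\alpha\|^2\qquad\text{and}\qquad g(X)+\tfrac{c_2}2\|X\|^2$$
are convex on every tracial algebra, and
$$\kappa:=c_0-c_1T^2/2-c_2T\ge0.$$
If $\kappa=0$, we also require $L\ge\|\alpha\|^2/C-C$ and $g\ge-C$.

**Theorem 1.**

(a) *Assume (H1) and (H2). Let $x^n\in\mathcal H_n$ and let $x$ be a self-adjoint $L^2$ tuple. If $\arctan x^n\to\arctan x$ in law and $\|x^n\|\to\|x\|$, then $V_n(t,x^n)\to\overline V(t,x)$.*

(b) *The threshold is sharp. Let $d=4$, $T=1$ and $L=\frac12\|\alpha\|^2$, with any $\beta_C,\beta_F$. For every $c_2>1$ there is a bounded smooth $g$, with $g+\frac{c_2}2\|\cdot\|^2$ convex, and a sequence $x^n$ converging in law with bounded operator norms, such that $V_n(0,x^n)$ does not converge.*

The case $c_0=c_1=c_2=0$ of (a) already contains the main theorem of [1].

To define smoothness, let $\mathcal W$ be the set of functions $\int e^{iv\,\cdot}\rho(dv)$, where $\rho$ is a complex measure and $|\rho|$ has all moments. Let $\ell(Z)$ denote any real linear combination of the $Z_j$. A cost is **smooth** if it is a finite sum of terms of two kinds:

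1. $\tau(\psi(\ell(Z)))$, with $\psi$ real and $\psi''\in\mathcal W$;
2. $F(\tau(w_1),\dots,\tau(w_r))$, where $F\in C^\infty(\mathbb C^r;\mathbb R)$ and each $w_i$ is a product of factors $\psi(\ell(Z))$ with $\psi$ bounded and $\psi'\in\mathcal W$.

This class contains the quadratic forms $\sum c_{ij}\tau(Z_iZ_j)$ and the cylindrical functions of [1] with smooth outer function. Smooth costs satisfy (H1).

**Theorem 2.** *Let $L,g$ be smooth and satisfy (H2) with $\kappa>0$. There are $C,\gamma>0$ such that*
$$|V_n(t,x)-\overline V(t,x)|\le Cn^{-\gamma}\qquad\text{for all }n,\ t\in[0,T],\ x\in\mathcal H_n.$$

**Theorem 3.** *Under the same assumptions, fix $t$, $k$ and $y\in\mathcal H_k$. There are numbers $V^{(i)}$ such that, for every $K$,*
$$V_{kN}(t,y\otimes1_N)=\overline V(t,y)+\sum_{i=1}^{K-1}V^{(i)}N^{-2i}+O(N^{-2K}).$$
*For every smooth $h$, the expectation $\mathbb E\,h(X_T)$ along the optimal trajectory also has a complete expansion in $N^{-2}$.*

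The resulting rate $N^{-2}$ is optimal. Take $d=T=\beta_F=1$, $\beta_C=0$, $L=\frac12\|\alpha\|^2$ and $g=\varepsilon(\tau\sin X)^2$ with $\varepsilon>0$ small. Then $\overline V(0,0)=0$. By the Cole–Hopf formula and Johansson's central limit theorem [10],
$$n^2V_n(0,0)=-\log\mathbb E\,e^{-\varepsilon(\operatorname{Tr}\sin W_1)^2}$$
has a positive limit.

**Corollary 4.** *Let $U$ be a smooth cost, or the trace of a self-adjoint noncommutative polynomial. Suppose that, for some $\kappa>0$, $U-\frac\kappa2\|\cdot\|^2$ is convex on every $\mathcal H_n$. Let $\mu_n\propto e^{-n^2U}dX$. Then, for every polynomial $P$, both*
$$\frac1{n^2}\log\frac{\int e^{-n^2U}dX}{\int e^{-n^2\|X\|^2/2}dX}\qquad\text{and}\qquad\int\operatorname{tr}P\,d\mu_n$$
*have asymptotic expansions to all orders in $n^{-2}$.*

For these potentials, this removes the smallness restriction of [6, 7, 8]. We do not treat the transport maps or the more general function spaces of [8]. We also do not determine the best $\gamma$, or settle the general non-convex problem at $x=0$.

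The main new step is Proposition 7, a dimension-free bound on all Malliavin derivatives of the optimal control. It places the free optimizer in an algebra of rapid decay, where the matrix optimality equation can be solved order by order.

Throughout, constants are independent of the matrix size. We take $t=0$, since shortening the horizon preserves all hypotheses and bounds.

## 2. The convex structure

Let $\mu$ be Lebesgue measure on $[0,T]$ plus a unit mass at an extra point $*$. Put $Z_s=(X_s,\alpha_s)$ and $f_s=L$ for $s\le T$. Put $Z_*=X_T$ and $f_*=g$.

Let $\mathbb H$ be the Hilbert space of adapted controls, and $\mathbb K$ that of all square-integrable processes of the same shape as $Z$. The cost is
$$J(\alpha)=\mathbb E\int f_s(Z_s)\,d\mu(s),\qquad Z=\zeta+A\alpha,$$
where $\zeta$ is the uncontrolled process and $A:\mathbb H\to\mathbb K$ is bounded. Its adjoint is
$$(A^*P)_s=\mathsf E_s\Big[P^\alpha_s+\int_s^TP^X_u\,du+P_*\Big].\tag{1}$$
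Here $\mathsf E_s$ is conditional expectation at time $s$. In the free problem it combines the classical and the tracial conditional expectations. An index $n$ marks the matrix problem when needed.

Call $J$ *$\kappa$-convex* if $J-\frac\kappa2\|\cdot\|^2$ is convex. This holds by (H2) and the inequality $\|\int_0^s\alpha\|^2\le s\int_0^T\|\alpha\|^2$.

For bounded $\|x\|$, nearly optimal controls are uniformly bounded in $\mathbb H$. This follows from strong convexity and (H1) if $\kappa>0$, and from coercivity if $\kappa=0$. It has two consequences. First, $V_n$ and $\overline V$ are locally Lipschitz in $x$, uniformly in $n$. Second, adding $\varepsilon\|\alpha\|^2$ to $L$ changes them by $O(\varepsilon)$. **We may therefore assume $\kappa>0$.**

For small $\varepsilon>0$, write $f_s=\phi_s+q_s$, where
$$q_s=\tfrac{c_0-\varepsilon}2\|\alpha\|^2-\tfrac{c_1+\varepsilon}2\|X\|^2\quad(s\le T),\qquad q_*=-\tfrac{c_2+\varepsilon}2\|X\|^2.$$
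Correspondingly, $J(\alpha)=\Phi(Z)+Q(\alpha)$. Each $\phi_s$ is $\varepsilon$-convex, and the quadratic functional $Q$ is $\kappa/2$-convex.

For tracial algebras $\mathcal N\subset\mathcal B$ we have Jensen's inequality
$$\phi_s(E_{\mathcal N}Z)\le\phi_s(Z).\tag{2}$$
Indeed, take copies of $Z$ in the free product of copies of $\mathcal B$ amalgamated over $\mathcal N$. Their averages converge in $L^2$ to $E_{\mathcal N}Z$, and convexity gives (2).

Consider an admissible free control with filtration $(\mathcal B_s)$. Put $\mathcal M_s=W^*(x,S_u:u\le s)$ and $\mathcal M=\mathcal M_T$. Future increments are free from $\mathcal B_s$, so $E_{\mathcal M}=E_{\mathcal M_s}$ on $\mathcal B_s$. Thus $E_{\mathcal M}\alpha$ is adapted.

Replacing $\alpha$ by $E_{\mathcal M}\alpha$ does not increase $\Phi$, by (2). It does not increase $Q$, by orthogonality and positivity of the quadratic part of $Q$. Hence
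$$\overline V(0,x)=\min J\quad\text{over controls adapted to }(\mathcal M_s).\tag{3}$$
For convex costs, this reduction is in [1]. From now on $\alpha$ denotes the unique minimizer in (3), and $\alpha^n$ the matrix minimizer.

## 3. Proof of Theorem 1

**Lemma 5.** *Let $\phi=\phi_s$, and let $\phi^*(P)=\sup_Y\{\langle P,Y\rangle-\phi(Y)\}$, computed in the algebra containing $P$. If matrix tuples $P^n$ converge in law to $P$ with bounded operator norms, then $\limsup\phi^*(P^n)\le\phi^*(P)$.*

*Proof.* The maximizer $Y^n$ is a unitarily equivariant, $\varepsilon^{-1}$-Lipschitz function of $P^n$, and $\|Y^n\|\le C$.

Let the unitary $u$ exchange eigenvectors for the largest and smallest eigenvalues of $Y^n_j$, and fix their orthogonal complement. Then
$$\sqrt{2/n}\,(\lambda_{\max}-\lambda_{\min})\le\|uY^nu^*-Y^n\|\le\varepsilon^{-1}\|uP^nu^*-P^n\|\le C/\sqrt n.$$
So $\|Y^n\|_\infty\le C$.

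Along a subsequence realizing the limsup, $(P^n,Y^n)$ therefore converges in law to some $(P,Y)$. By (H1), the limsup equals $\langle P,Y\rangle-\phi(Y)$. By (2), replacing $Y$ with $E_{W^*(P)}Y$ does not decrease this quantity. ∎

### Part (a)

Let $\chi_R$ be truncation to $[-R,R]$. Then $\chi_R(x^n)\to\chi_R(x)$ in law, and
$$\|x^n-\chi_R(x^n)\|^2\le\|x^n\|^2-\|\chi_R(x^n)\|^2\longrightarrow\|x\|^2-\|\chi_R(x)\|^2.$$
By the uniform local Lipschitz bound, we may assume $\sup_n\|x^n\|_\infty<\infty$.

A *polynomial process* is a finite sum of terms
$$\varphi(s,W^0)\,p(x,S_s,S_{t_1},\dots,S_{t_m}),$$
where $\varphi$ is scalar and square-integrable, $p$ is a tuple of polynomials, and $S_*=S_T$. Such processes are dense in $\mathbb K$. A *polynomial control* is one in which each $\varphi$ is adapted and vanishes until all the times $t_i$ in its term have passed. These are dense in $\mathbb H$, by approximation with step processes.

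Substituting $(x^n,W)$ for $(x,S)$ turns a polynomial process $P$ into a matrix process $P^n$, and a polynomial control $\eta$ into a matrix control $\eta^n$. We claim that
$$J_n(\eta^n)\to J(\eta),\qquad\limsup\Phi_n^*(P^n)\le\Phi^*(P),\qquad\|A_n^*P^n\|\to\|A^*P\|,\tag{4}$$
and that inner products of polynomial processes converge.

For fixed $(s,W^0)$, the substituted tuples converge almost surely in law, with bounded operator norms, by Voiculescu's asymptotic freeness theorem [11, §5.4]. Gaussian moment bounds and quadratic growth allow us to integrate. Since $\Phi^*$ is the integral of the $\phi_s^*$, (H1) and Lemma 5 give everything except the last limit in (4).

For that limit, let $\widetilde W$ agree with $W$ up to time $s$ and have independent increments afterwards. Define $\widetilde S$ similarly, with free increments. Then, boundedly in all the time variables,
$$\mathbb E\langle\mathsf E_sp,\mathsf E_sp'\rangle=\mathbb E\langle p(x^n,W),p'(x^n,\widetilde W)\rangle\longrightarrow\langle p(x,S),p'(x,\widetilde S)\rangle=\langle E_{\mathcal M_s}p,E_{\mathcal M_s}p'\rangle.$$
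With (1), this proves (4).

The first limit in (4) gives $\limsup V_n\le\overline V$. For the lower bound, put $Z=\zeta+A\eta$ and
$$\mathcal D(\eta,P)=\langle P,Z\rangle-\Phi^*(P)+Q(\eta)-\kappa^{-1}\|A^*(P+\nabla q(Z))\|^2.$$
Fenchel's inequality and the $\kappa/2$-convexity of $Q$ show that every control costs at least $\mathcal D(\eta,P)$. The same holds for matrices. By (4),
$$\liminf V_n\ge\mathcal D(\eta,P)$$
for polynomial pairs $(\eta,P)$, and hence for all pairs by continuity.

At $\eta=\alpha$, the subdifferential chain rule gives $P\in\partial\Phi(Z)$ with $A^*(P+\nabla q(Z))=0$. For this pair, $\mathcal D(\alpha,P)=J(\alpha)=\overline V$. ∎

Strong convexity now also gives, for every polynomial control $\eta$,
$$\limsup_n\|\alpha^n-\eta^n\|^2\le\tfrac2\kappa\big(J(\eta)-J(\alpha)\big).\tag{5}$$

### Part (b)

We use spectral gap to distinguish matrix approximations of the same law, as in [12]. By Hastings's theorem [13] and asymptotic freeness of Haar unitaries, there are triples $y^n$ with $\|y^n\|_\infty\le\pi$ that converge in law and satisfy, for large $n$,
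$$\|Z-\operatorname{tr}Z\|\le C\sum_{j=1}^3\|[e^{iy_j^n},Z]\|\qquad(Z\in M_n).\tag{6}$$

Fix $0<\delta<c_2-1$. Choose a smooth even function $u$ with $u(1)=0$ and $u'(z)=\delta(z^3-z)$ on $[-1,1]$, such that $u'$ is increasing on $[1,\infty)$ and equals $z$ for large $z$. Then $u(z)\ge c(|z|-1)^2$. The function $\psi=u-z^2/2$ is constant near infinity, and $\psi''\ge-1-\delta$. Set
$$g(Y,Z)=\tau\psi(Z)+\varepsilon\sum_{j=1}^3\|[e^{iY_j},\sin Z]\|^2+\varepsilon(\tau\sin Z)^2.$$
This cost is smooth, bounded and Lipschitz. The Hessian of the last two terms is $O(\varepsilon)$, by (7) below. So $g+\frac{c_2}2\|\cdot\|^2$ is convex for small $\varepsilon$.

Without noise, the value at $(y,0)$ is
$$\min_{Y,Z}\Big\{\tfrac12\|Y-y\|^2+\operatorname{tr}u(Z)+\varepsilon\sum_j\|[e^{iY_j},\sin Z]\|^2+\varepsilon(\operatorname{tr}\sin Z)^2\Big\}.$$
At $y=y^{n/2}\otimes1_2$ this is zero: take $Y=y$ and $Z=1\otimes\operatorname{diag}(1,-1)$. At $y=y^n$ it is bounded away from zero. Otherwise, along a subsequence, $\||Z|-1\|\to0$, while (6) would give $\|\sin Z\|\to0$.

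Use the first choice for even $n$ and the second for odd $n$. The resulting sequence $x^n$ converges in law.

Noise changes the value by at most $C\operatorname{Lip}(g)(\beta_C+\beta_F)$. Replace $g$ by $R^2g(\cdot/R)$ and $x^n$ by $Rx^n$. This preserves $c_2$ and multiplies the gap by $R^2$, while the effect of the noise is $O(R)$. Taking $R$ large completes the proof. ∎

## 4. Dimension-free regularity

From now on the costs are smooth. If $\beta_F=0$, the projection argument of §2 reduces both problems to $W^*(x)$, and Theorems 2 and 3 hold with no error. So assume $\beta_F>0$.

### 4.1 Derivatives of the costs

If $\psi'=\int e^{iv\,\cdot}\rho(dv)$, Duhamel's formula gives
$$D\psi(Y)[h]=\int\rho(dv)\int_0^1e^{iuvY}h\,e^{i(1-u)vY}\,du.$$
Consequently, for $r\ge2$, the derivative $D^rf(Z)[h_1,\dots,h_r]$ is a superposition of terms
$$\theta(Z)\prod_{i=1}^m\tau\big(a_{i,1}h_{i,1}\cdots a_{i,r_i}h_{i,r_i}\big),\qquad r_i\ge1,\quad\sum_ir_i=r.\tag{7}$$
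In each term, every direction $h_1,\dots,h_r$ occurs exactly once, through one of its coordinates. The scalar $\theta$ is a constant or a derivative of $F$. The $a$'s are products of bounded factors $\psi(\ell(Z))$ and $e^{iv\ell(Z)}$.

Both $\theta$ and the $a$'s are uniformly bounded, with Lipschitz constants $O(1+\sum|v|)$. The mixing measure is independent of $Z$ and of the algebra, and has all moments in the frequencies $v$. In particular, $\nabla f$ is uniformly Lipschitz.

For a tensor $R\in E_1\otimes\dots\otimes E_r$ over Hilbert spaces, with $r\ge2$, let $\|R\|_{[i]}$ be its operator norm from $E_i$ to $\bigotimes_{j\ne i}E_j$. Define
$$|R|=n^{2-r}\max_i\|R\|_{[i]}.$$
Dimension-free norms on higher derivatives appear, in a different form, in Sjöstrand's work [14].

**Lemma 6.**

(i) *Contracting one leg of $R$ with one leg of $R'$ gives a tensor of norm at most $|R|\,|R'|$.*

(ii) *For a smooth cost on $n\times n$ matrices, $|D^rf|\le C_r$ for all $r\ge2$.*

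*Proof.* (i) Fix an uncontracted leg, say of $R$. The associated operator is that of $R$, followed by an identity tensored with the operator of $R'$ at the contracted leg. So the operator norms are submultiplicative. The powers of $n$ agree because the result has $r+r'-2$ legs.

(ii) Complexify and use the orthonormal basis $\sqrt n\,e_{ij}$. The tensor $\operatorname{tr}(h_1\cdots h_r)$ has $n^r$ nonzero entries, each equal to $n^{r/2-1}$. Its Hilbert–Schmidt norm is therefore $n^{r-1}$. For $r\ge2$, fixing one leg at different basis vectors gives orthogonal tensors of norm $n^{r-2}$.

The $a$'s in (7) act boundedly on individual legs, which settles the terms with $m=1$. A term with $m\ge2$ has Hilbert–Schmidt norm at most $Cn^{r-m}\le Cn^{r-2}$. ∎

We regard the $r$-th derivative of a vector-valued map as a tensor with $r+1$ legs. Each term of the higher-order chain rule is built by contractions as in (i). We call such terms *trees*.

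### 4.2 The optimal control

Strong convexity makes $x\mapsto\alpha^n$ uniformly Lipschitz. Put $\iota=\partial_x\zeta$. The envelope theorem gives $\nabla V_n=\iota^*\nabla f(Z)$. Hence $p=\nabla V_n$ is Lipschitz in $x$, and bounded at $x=0$, uniformly in $n$ and $t$.

Let $\mathsf H(x,p)=\min_a\{L(x,a)+\langle p,a\rangle\}$, with minimizer $\hat\alpha(x,p)$. For fixed $n$, standard control theory [15] gives the uniformly parabolic equation
$$\partial_tV_n+\frac{\beta_F^2}{2n^2}\Delta V_n+\frac{\beta_C^2}2D^2V_n[\mathbf 1,\mathbf 1]+\mathsf H(x,\nabla V_n)=0,\qquad V_n(T)=g.\tag{8}$$
Since $\nabla V_n$ grows linearly, parabolic estimates on unit cylinders show that $V_n$ is smooth, with derivatives of polynomial growth. We use this only qualitatively. The optimal feedback is $\mathsf b(s,x)=\hat\alpha(x,p(s,x))$.

Let $\mathbb E^W$ denote expectation over $W$ alone, and $\Pi_m$ the projection onto its $m$-th Wiener chaos.

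**Proposition 7.** *For every $r$, uniformly in $n$, $x$ and $s$,*
$$\sum_{m\ge0}(1+m)^r\,\mathbb E^W\|\Pi_m\alpha^n_s\|^2\le C_r\big(1+\|x\|+\sup_u|W_u^0|\big)^2.$$

*Proof.* Differentiate $\nabla_\alpha L(x,\hat\alpha)+p=0$ repeatedly. Since $\nabla^2_\alpha L\ge c_0>0$, Lemma 6 and induction give $|D^r\hat\alpha|\le C_r$ for $r\ge1$.

We next show $|D^rp|\le C_r$. The case $r=1$ is known. Let $\mathcal L$ be the generator of the optimal diffusion. Differentiating (8) gives
$$(\partial_t+\mathcal L)p+\nabla_XL(x,\mathsf b)=0.$$
Differentiate $r\ge2$ more times. Apart from $(\partial_t+\mathcal L)D^rp$, all terms are trees in derivatives of $L$ and $\hat\alpha$ and in $Dp,\dots,D^rp$. Each contains $D^rp$ at most once. By induction,
$$|(\partial_t+\mathcal L)D^rp|\le C_r(1+|D^rp|).$$
The terminal value $D^{r+1}g$ is bounded by Lemma 6. Dynkin's formula and Gronwall's inequality, applied to the finite function $s\mapsto\mathbb E|D^rp(s,X_s)|$ from any starting point, prove the claim. Thus $|D^r\mathsf b|\le C_r$.

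Now shift $W$ by $\int_0^\cdot h$, where $h\in L^2([0,T];\mathcal H_n)$, and differentiate the state equation pathwise in $h$. The first derivative is bounded by Gronwall's inequality. For $r\ge2$,
$$D^rX_s=\int_0^s\big(D\mathsf b\,D^rX_u+\text{trees in derivatives of }\mathsf b\text{ and lower derivatives of }X_u\big)\,du.$$
Therefore
$$|D^rX_s|+|D^r\alpha^n_s|\le C_r\qquad(r\ge1).\tag{9}$$

The output leg has dimension $dn^2$, so
$$\|D^r\alpha^n_s\|_{HS}\le\sqrt d\,n\cdot n^{r-1}C_r.$$
The $r$-th Malliavin derivative with respect to $B=nW$ is $n^{-r}D^r\alpha^n_s$. Its Hilbert–Schmidt norm is thus at most $\sqrt d\,C_r$. Its expected squared norm equals
$$\sum_mm(m-1)\cdots(m-r+1)\,\mathbb E^W\|\Pi_m\alpha^n_s\|^2.$$
This controls the terms with $m\ge r$. The others are bounded using the linear growth of $\mathsf b$. ∎

## 5. Proof of Theorem 2

We compare sizes $n$ and $2n$. Comparison with amplifications is in the spirit of [16].

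For a linear map $R$ between spaces of tuples of $2n\times2n$ matrices, put $\|R\|_{hs}=(2n)^{-1}\|R\|_{HS}$. This norm identifies the map $h\mapsto ahb$ isometrically with $a\otimes b\in L^2\otimes L^2$. Let $\mathcal E$ be the space of maps of the form $R_0\otimes\mathrm{id}_{M_2}$.

**Lemma 8.** *There are $C,\gamma>0$ such that, for all $t$ and $y\in\mathcal H_n$, the complexified Hessian $\nabla^2V_{2n}(t,y\otimes1_2)$ lies within $hs$-distance $Cn^{-\gamma}$ of $\mathcal E$.*

*Proof.* Let $G_s=\nabla^2f_s(Z_s)$ along the optimal trajectory. Put $\mathbf H=A^*GA$, so that $\kappa\le\mathbf H\le C_0$. Differentiating $A^*\nabla f(Z)=0$ and $\nabla V_{2n}=\iota^*\nabla f(Z)$ in the initial point gives
$$\nabla^2V_{2n}=\iota^*\big(G\iota-GA\mathbf H^{-1}A^*G\iota\big).\tag{10}$$
Replacing $\mathbf H^{-1}$ by $C_0^{-1}\sum_{i<j}(1-\mathbf H/C_0)^i$ causes an error at most $C\vartheta^j$, for some $\vartheta<1$. This holds in operator norm, and hence in $hs$-norm. We now analyze the truncated expression.

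Let $\mathcal U_\Lambda$ be the set of random matrices $a(W^0,W)$ such that:

- $\|a\|_\infty\le1$;
- $a$ is $\Lambda$-Lipschitz under the shifts of $W$ used in (9);
- $a$ is equivariant under conjugation of $W$ by $1\otimes U(2)$.

Let $\mathcal C(M,\Lambda)$ consist of the random linear maps whose blocks lie in $M$ times the $L^2$-closed absolutely convex hull of $\{a\otimes b:a,b\in\mathcal U_\Lambda\}$. These maps have operator norm at most $CM$. A process of linear maps has *type $(M,\Lambda,\delta)$* if it is within $\delta$, in $L^2(\mu\otimes\mathbb P;hs)$, of a process with values in $\mathcal C(M,\Lambda)$.

We claim that each of $A$, $G$ and $A^*$ sends type $(M,\Lambda,\delta)$ to type
$$\big(CM,\ \Lambda+C,\ C\delta+CM(1+\Lambda)/n\big).\tag{11}$$

For $A$, this follows from convexity of $\mathcal C(M,\Lambda)$.

For $G$, use (7) with $r=2$. The optimal process is equivariant, and it is Lipschitz by (9). So the single-trace part of $G_s$ lies in $\mathcal C(C,C)$, after the frequency factors are absorbed into the mixing measure. Composition with it sends $\mathcal C(M,\Lambda)$ into $\mathcal C(CM,\Lambda+C)$. The double-trace part is a bounded superposition of rank-one maps, so its $hs$-norm is $O(1/n)$.

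For $A^*$, first let $\mathbb E'$ average over the future increments of $W$. The Gaussian Poincaré inequality bounds the conditional covariance operator of $a\in\mathcal U_\Lambda$ by $C\Lambda^2/n^2$. Since $\mathbb E'\|b\|^2\le1$, it follows that
$$\|\mathbb E'(a\otimes b)-\mathbb E'a\otimes\mathbb E'b\|_{hs}\le C\Lambda/n.\tag{12}$$
Moreover $\mathbb E'a,\mathbb E'b\in\mathcal U_\Lambda$. Averaging over the future of $W^0$ preserves $\mathcal C(M,\Lambda)$ by convexity. This proves (11).

The process $\iota$ has type $(1,0,0)$. So the truncated bracket in (10) has type $(C^j,Cj,C^j/n)$. Finally, $\iota^*$ takes the full expectation and integrates in time. Equivariance gives $\mathbb E^Wa\in M_n\otimes1$ for $a\in\mathcal U_\Lambda$. By (12), the result lies within $C^j/n$ of $\mathcal E$.

The total error is at most $C\vartheta^j+C^j/n$. Take $j$ to be a small multiple of $\log n$. ∎

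Put $u(t,y)=V_{2n}(t,y\otimes1_2)$. By equivariance, the gradient of $V_{2n}$ at $y\otimes1_2$ is $\nabla u\otimes1_2$, and the minimizer defining $\mathsf H$ there lies in $\mathcal H_n\otimes1_2$.

Let $\mathsf Q$ be the orthogonal projection onto $M_n^d\otimes1_2$. Then $u$ satisfies (8) at size $n$, with the same terminal condition, up to the error
$$\frac{\beta_F^2}{2n^2}\operatorname{Tr}\big[(\mathsf Q-\tfrac14)\nabla^2V_{2n}\big].$$
This trace vanishes on $\mathcal E$. By Lemma 8 and Cauchy–Schwarz, the error is $O(n^{-\gamma})$. The usual verification argument by Itô's formula gives
$$|V_{2n}(t,y\otimes1_2)-V_n(t,y)|\le Cn^{-\gamma}.$$
Sum over the sizes $2^jn$. Since $V_{2^jn}(t,y\otimes1)\to\overline V(t,y)$ by Theorem 1, Theorem 2 follows. ∎

## 6. Proof of Theorem 3

Let $n=kN$ and $H=L^2([0,T];\mathbb R^{dk^2})$. Let $(E_\nu)$ be an orthonormal basis of $(M_k)_{sa}$. We can write
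$$W^j=k^{-1}\sum_\nu E_\nu\otimes W^{j,\nu},$$
with independent $N\times N$ GUE Brownian motions $W^{j,\nu}$. They define a Gaussian field $W(h)$, $h\in H$, with
$$\mathbb E\,W(h)_{ab}W(h')_{a'b'}=N^{-1}\langle h,h'\rangle\delta_{ab'}\delta_{ba'}.$$

Let $\Gamma(H)$ be the free semicircular algebra, so that $L^2(\Gamma(H))=\mathcal F=\bigoplus_{m\ge0}H_{\mathbb C}^{\otimes m}$. The same formula with semicircular entries defines a free Brownian motion in $M_k\otimes\Gamma(H)$, compatible with the natural filtration [17]. By (3), $\alpha$ is also optimal in this algebra. Hence
$$A^*\nabla f(Z)=0,\qquad Z=\zeta+A\alpha.\tag{13}$$

### 6.1 Wick calculus with traces

Trace fluctuations will be recorded by additional Fock factors; compare [18]. Let $\mathcal F^\circ=\mathcal F\ominus\mathbb C$ and
$$\mathcal K_j=M_k\otimes\mathcal F\otimes(\mathcal F^\circ)^{\otimes j}.$$
Let $\mathsf N$ be the total degree. Let $\mathcal S_j\subset\mathcal K_j$ be the space on which all the norms $\|\xi\|_{(r)}=\|(1+\mathsf N)^r\xi\|$ are finite. Put
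$$\mathcal S_{[l]}=\bigoplus_{j\le l,\ j\equiv l\ (\mathrm{mod}\ 2)}\mathcal S_j.$$

For a word $w=h_1\otimes\dots\otimes h_m$, write $w(W)=W(h_1)\cdots W(h_m)$. Define
$$\mathsf w(a\otimes w_0\otimes\dots\otimes w_j)=a\otimes{:}\,w_0(W)\operatorname{Tr}w_1(W)\cdots\operatorname{Tr}w_j(W)\,{:}.$$
The colons denote entrywise Wick ordering, that is, projection onto the top chaos. We call $w_0$ the *open word*. The map $\mathsf w$ extends continuously in each degree. Set
$$\pi(\xi)=\mathsf w\big(1_{\{\mathsf N\le N^{1/30}\}}\xi\big).$$

The following properties are immediate.

**(P1)** The map $\pi$ respects adjoints. It intertwines conditional expectation at time $s$ with the projection that applies $1_{[0,s]}$ to every letter.

**(P2)** For $\xi\in\mathcal S_j$, we have $\operatorname{tr}\pi(\xi)=\pi((\tau\otimes\mathrm{id})\xi)+N^{-1}\pi(\xi')$. Here $\xi'\in\mathcal S_{j+1}$ is obtained by closing a nonempty open word into a trace.

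**(P3)** The expectation $\mathbb E\operatorname{tr}\pi(\xi)$ equals $\tau(\xi)$ if $j=0$, and is zero if $j>0$.

We use two facts about free Wick products [19, §5.3]. The product of two words is the sum of their nested contractions across the junction. An element of degree $m$ satisfies the Haagerup–Bożejko inequality $\|\xi\|_\infty\le C_k(m+1)\|\xi\|$. Thus $\mathcal S_0$ is a subalgebra of $M_k\otimes\Gamma(H)$. It acts on the open word of $\mathcal S_j$ from both sides.

Write $\|Y\|_p^p=\mathbb E\operatorname{tr}|Y|^p$.

**Lemma 9.** *There are continuous bilinear maps $*_e:\mathcal S_j\times\mathcal S_{j'}\to\mathcal S_{[j+j'+e]}$, for $e\ge0$, with the following properties. For all $j,j',K$ and $p<\infty$, there are $C,r$ such that $\|\pi(\xi)\|_p\le C\|\xi\|_{(r)}$ and*
$$\Big\|\pi(\xi)\pi(\xi')-\sum_{e<K}N^{-e}\pi(\xi*_e\xi')\Big\|_p\le CN^{-K}\|\xi\|_{(r)}\|\xi'\|_{(r)}.$$
*If one factor lies in $\mathcal S_0$, then $*_0$ is its action on the other.*

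*Proof.* Call a tensor *pure* if each of its words has a fixed length. Let $\xi_1,\dots,\xi_r$ be pure, with $M$ letters and $j$ traces in total. Wick's theorem gives
$$\mathsf w(\xi_1)\cdots\mathsf w(\xi_r)=\sum_\sigma N^{-e(\sigma)}\mathsf w(\xi_\sigma).\tag{14}$$
Here $\sigma$ runs over the partial pairings of the letters that pair no two letters of the same factor. The tensor $\xi_\sigma$ is the corresponding contraction. As there are no self-contractions, Cauchy–Schwarz gives $\|\xi_\sigma\|\le C_k^r\prod\|\xi_i\|$.

To describe $e(\sigma)$, note that the right matrix index of each paired letter $i$ is identified with the left index of $\sigma(i)$. Call this identification the *link* of $i$. Following the indices produces one open word and some loops. A loop without unpaired letters is *empty* and contributes a factor $N$. The other loops become the traces of $\xi_\sigma$, written in any fixed order and with any fixed starting letters. Thus, with $|\sigma|$ the number of pairs,
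$$e=e(\sigma)=|\sigma|-\#\{\text{empty loops}\}.$$

Each pair changes the total number of loops by $\pm1$. So the number of traces of $\xi_\sigma$ is at most $j+e$ and has the same parity.

*Counting pairings.* Let $\ell_i$ be the number of empty loops with $i$ links. Let $z$ be the number of links not on empty loops. Since there are $2|\sigma|$ links,
$$z+\sum_{i\ge3}(i-2)\ell_i=2e+\ell_1.\tag{15}$$
An empty loop with one link pairs adjacent letters, which must straddle a junction between factors. Hence $\ell_1\le r-1$. For $r=2$, (15) gives $e\ge0$. The same follows for every $r$ by multiplying one factor at a time, since $e$ is additive.

By (15), at most $6e+4r$ links fail to lie on an empty loop with two links. If the link of $i$ does lie on such a loop, then the successor of $i$ is paired with the predecessor of $\sigma(i)$.

So $\sigma$ is a union of runs $i+u\mapsto i'-u$. Every maximal run either ends at one of the exceptional links or fills a whole trace. Each run is specified by three integers at most $M$. Therefore
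$$\#\{\sigma:e(\sigma)=e\}\le(1+M)^{3(6e+4r+j)}.\tag{16}$$

*Estimates.* We may assume that $N$ is large and $p$ is even. Let $\xi$ be pure, with $j$ traces and degree $M\le2N^{1/30}$. Apply (14) and (16) to $|\mathsf w(\xi)|^p$. Only complete pairings contribute to the expectation. Summing the geometric series in $e$ gives
$$\|\mathsf w(\xi)\|_p\le C(1+pM)^{12+3j}\|\xi\|,\tag{17}$$
uniformly in $j$.

Define $\xi*_e\xi'=\sum_{e(\sigma)=e}\xi_\sigma$ for pure tensors. Suppose both have degree at most $N^{1/30}$, with $M$ letters and $j$ traces in total. By (16) and (17), the terms of (14) with a given $e$ have total $L^p$-norm at most
$$C(1+pM)^{36+6j}\big((1+pM)^{21}/N\big)^e\,\|\xi\|\|\xi'\|.$$
The sum over $e\ge K$ is at most $N^{-K}\|\xi\|\|\xi'\|$ times a polynomial in $M$.

For a fixed number of traces, there are polynomially many pure components of each degree. Summing over them proves continuity of $*_e$ and both estimates. The errors caused by the cutoff are smaller than every power of $1/N$, by rapid decay and (17).

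*The leading product.* Suppose that the left factor has no traces, $e=0$ and $\sigma\ne\emptyset$. The left index of its first paired letter lies on the open word, so $z\ge1$. Equation (15) forces $z=\ell_1=1$ and $\ell_i=0$ for $i\ge3$. The description by runs then shows that $\sigma$ is a nested contraction across the junction. Conversely, every such contraction has $e=0$. This is the free product formula. The other side is symmetric. ∎

### 6.2 Expandable sequences

We now allow measurable dependence on parameters in a finite measure space. The parameters are $(s,W^0)$ and auxiliary integration variables, including the frequencies in (7). The $L^p$-norms include integration over them.

A coefficient is *regular* if each of its norms $\|\cdot\|_{(r)}$ lies in every $L^p$, $p<\infty$. A sequence $Y_N$ of random matrices is *expandable from order $l$* if there are regular $\xi_i\in\mathcal S_{[i]}$ such that
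$$Y_N=\sum_{l\le i<K}N^{-i}\pi(\xi_i)+O(N^{-K})\quad\text{in }L^p,\qquad\text{for all }K\text{ and }p<\infty.$$
We call $\xi_l$ the *first coefficient* of this expansion. "Expandable" alone means from order $0$. We never need the coefficients to be unique.

By Lemma 9 and (P1)–(P2), expandability is preserved by sums, products, adjoints, traces, integration over parameters, $A_n$ and $A_n^*$. Starting orders add under products. By (P3) and the parity condition in $\mathcal S_{[i]}$,
$$\text{if }Y_N\text{ is expandable, then }\mathbb E\operatorname{tr}Y_N\text{ has a complete expansion in }N^{-2}.\tag{18}$$

We also need a description of $\mathcal S_0$. Multiplication by an element of degree $m$ changes degrees by at most $m$. Together with the Haagerup–Bożejko inequality, this shows that for $\xi\in\mathcal S_0$ the map
$$\omega\longmapsto e^{i\omega\mathsf N}\,\xi\,e^{-i\omega\mathsf N}\tag{19}$$
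is smooth in operator norm. Here $\xi$ acts by left or by right multiplication, and the derivatives are bounded by the norms $\|\xi\|_{(r)}$. Conversely, applying (19) to the unit vector $1$ bounds the norms $\|\xi\|_{(r)}$ by those derivatives.

Duhamel's formula now shows that $e^{i\xi}\in\mathcal S_0$ for self-adjoint $\xi\in\mathcal S_0$, with norms bounded polynomially in those of $\xi$.

**Lemma 10.** *Let $Z_N$ be self-adjoint and expandable, with self-adjoint first coefficient $Z$, and let $f$ be smooth. Then $f(Z_N)$ and $\nabla f(Z_N)$ are expandable, with first coefficients $f(Z)$ and $\nabla f(Z)$.*

*Suppose also that $Y_N$ is self-adjoint and expandable from order $l\ge1$, with first coefficient $\eta$. Then $\nabla f(Z_N+Y_N)-\nabla f(Z_N)$ is expandable from order $l$, with first coefficient $(\nabla^2f(Z)\otimes\mathrm{id})\eta$.*

*Proof.* Let $R_N$ be a self-adjoint expandable sequence with self-adjoint first coefficient $\xi$. For $u\in[0,1]$, put $U(u)=\pi(e^{iu\xi})$. By Lemma 9,
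$$\Delta(u)=iR_NU(u)-U'(u)$$
is expandable from order $1$. Duhamel's formula gives
$$e^{iuR_N}=U(u)+\int_0^ue^{i(u-u')R_N}\Delta(u')\,du'.$$
Iterate this $K$ times. The term with $m$ factors $\Delta$ is expandable from order $m$. The remainder is an integral of a unitary times $K$ factors $\Delta$, so it is $O(N^{-K})$ in every $L^p$. Hence $e^{iR_N}$ is expandable, with first coefficient $e^{i\xi}$.

The same conclusion holds for $\psi(R_N)$ whenever $\psi'\in\mathcal W$, because
$$\psi(R)=\psi(0)+\int\rho(dv)\int_0^1Re^{iuvR}\,du.$$
The outer function $F$ and its derivatives are handled by Taylor's formula. Their arguments are bounded, and differ from their limits by sequences expandable from order $1$. This proves the first assertion.

For the second, write the difference as $\int_0^1\nabla^2f(Z_N+uY_N)Y_N\,du$. By (7), it is a superposition of terms $\theta\,aY_Nb$ and $\theta\operatorname{tr}(aY_N)\,b$. Lemma 9 and (P2) identify their first coefficients. ∎

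### 6.3 The free optimizer and the linearized equation

**Lemma 11.** *The free optimizer $\alpha$ is a regular $\mathcal S_0$-valued process.*

*Proof.* Let $\Pi_m$ also denote the projection onto degree $m$ in $\mathcal K_0$. For a polynomial control $\eta$, Lemma 9 gives
$$\|\eta^n-\pi(\eta)\|\to0,\qquad\mathbb E^W\|\Pi_m\pi(\eta_s)\|^2\to\|\Pi_m\eta_s\|^2.$$
Let $\eta\to\alpha$ and use (5). For each $m$, we obtain
$$\big(\mathbb E^W\|\Pi_m\alpha^n_s\|^2\big)^{1/2}\longrightarrow\|\Pi_m\alpha_s\|$$
in $L^2$, as functions of $(s,W^0)$. By Fatou's lemma, the bounds of Proposition 7 hold for $\alpha$ almost everywhere. ∎

Let $G_s=\nabla^2f_s(Z_s)\otimes\mathrm{id}$ along the free optimizer. It acts on tuples from $\mathcal K_j$. Define adaptedness, $A$ and $A^*$ for $\mathcal K_j$-valued processes using the projections in (P1) and the filtration $(\mathcal F^0_s)$ of $W^0$.

The Hessian inequalities in (H2) are preserved by tensoring with an identity. So $\mathbf H=A^*GA$ satisfies $\kappa\le\mathbf H\le C$ on adapted processes.

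**Lemma 12.** *The operator $\mathbf H^{-1}$ preserves regular adapted processes.*

*Proof.* We first show that $\mathbf H^{-1}$ is bounded on $L^p(ds\otimes\mathbb P;\mathcal K_j^d)$ for $2\le p<\infty$. Let $\mathbf H\eta=\rho$, and put
$$\xi_s=\int_0^s\eta_u\,du,\qquad m_s^2=\mathbb E\Big[\int_0^T\|\rho_u\|^2du\,\Big|\,\mathcal F_s^0\Big].$$
Pair the equation with $1_E1_{(s,T]}\eta$, for $E\in\mathcal F^0_s$. The part of $\eta$ before time $s$ enters only through $\xi_s$. Coercivity therefore gives
$$\mathbb E\Big[\int_s^T\|\eta_u\|^2du\,\Big|\,\mathcal F_s^0\Big]\le C(\|\xi_s\|^2+m_s^2).$$
Next pair the equation at time $s$ with $\eta_s$. Using (1) and $\nabla_\alpha^2L\ge c_0$, we get
$$\|\eta_s\|\le C\big(\|\rho_s\|+\|\xi_s\|+m_s\big).$$
Gronwall's and Jensen's inequalities give the $L^p$ bound.

The group $e^{i\omega\mathsf N}$ commutes with $A$ and $A^*$. So conjugating $\mathbf H$ by it gives $\mathbf H(\omega)=A^*G(\omega)A$. The inverses $\mathbf H(\omega)^{-1}$ are uniformly bounded on each $L^p$.

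By (7), (19) and Lemma 11, $G_s(\omega)$ is smooth in $\omega$, and the norms of its derivatives lie in every $L^p$. If $\rho$ is regular, the resolvent identity and Hölder's inequality show that
$$\omega\longmapsto\mathbf H(\omega)^{-1}e^{i\omega\mathsf N}\rho=e^{i\omega\mathsf N}\mathbf H^{-1}\rho$$
is smooth in every $L^p$. This says exactly that $\mathbf H^{-1}\rho$ is regular. ∎

### 6.4 Solving the optimality equation

For every $l\ge1$ we construct an expandable control $\alpha^{(l)}$, with first coefficient $\alpha$, such that $\nabla J_n(\alpha^{(l)})$ is expandable from order $l$.

Take $\alpha^{(1)}=\pi(\alpha)$. Its controlled process is $\pi(Z)$. By Lemmas 10 and 11,
$$\nabla J_n(\alpha^{(1)})=A_n^*\nabla f(\pi(Z))$$
is expandable. Its coefficient of order zero vanishes by (13).

Given $\alpha^{(l)}$, let $\rho\in\mathcal S_{[l]}$ be the first coefficient of its gradient. By (P1), we may take $\rho$ adapted and self-adjoint. The process $\mathbf H^{-1}\rho$ has the same two properties, and it is regular by Lemma 12. Set
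$$\alpha^{(l+1)}=\alpha^{(l)}-N^{-l}\pi(\mathbf H^{-1}\rho).$$
By Lemma 10, the gradient changes by a sequence expandable from order $l$, with first coefficient $-A^*GA\mathbf H^{-1}\rho=-\rho$. This completes the induction.

Since $J_n$ is $\kappa$-convex,
$$0\le J_n(\alpha^{(l)})-V_n\le\frac{\|\nabla J_n(\alpha^{(l)})\|^2}{2\kappa}=O(N^{-2l}),\qquad\|\alpha^{(l)}-\alpha^n\|=O(N^{-l}).$$
By Lemma 10 and (18), $J_n(\alpha^{(l)})$ has a complete expansion in $N^{-2}$, with constant term $J(\alpha)=\overline V$. As $l$ is arbitrary, so does $V_n$.

Likewise, $\mathbb E\,h(X_T)$ under $\alpha^{(l)}$ has a complete expansion in $N^{-2}$. By (H1), it differs by $O(N^{-l})$ from its value under $\alpha^n$. This proves Theorem 3. ∎

## 7. Proof of Corollary 4

**Convexity on matrices suffices.** For $k=1$ and $y=0$, the proof of Theorem 3 needs convexity on arbitrary algebras only for (2), and to identify the constant term with $\overline V$. The other algebras it uses are $\Gamma(H)$ and those generated by limits of matrix tuples. Convexity passes to these from matrices by (H1).

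On these algebras, (2) follows directly for smooth costs. Indeed, $\nabla\phi(E_{\mathcal N}Z)$ lies in $L^2(\mathcal N)$, so it is orthogonal to $Z-E_{\mathcal N}Z$. Thus the expansions hold when convexity is assumed only on matrices.

**Operator-norm tails.** We use a standard consequence of uniform convexity. If $U$ is unitarily invariant and $\kappa/2$-convex, then
$$\mu_n(\|X\|_\infty>R)\le e^{-cnR^2}\qquad(R\ge R_0),\tag{20}$$
where $c$ and $R_0$ depend only on $d$, $\kappa$ and $\|\nabla U(0)\|$. To see this, note that the mean is a bounded tuple of scalars. Linear functionals are sub-Gaussian by the Bakry–Émery criterion [11, §4.4]. A net of the unit sphere of $\mathbb C^n$ then gives (20).

Fix $R\ge R_0$, and choose a real $\chi\in C_c^\infty$ equal to the identity on $[-2R,2R]$.

**Smooth potentials.** We may assume $\kappa\le1$. Take
$$T=\beta_F=1,\qquad\beta_C=0,\qquad L=\tfrac12\|\alpha\|^2,\qquad g=U-\tfrac12\|\cdot\|^2.$$
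On matrices, (H2) holds with $c_0=1$, $c_1=0$ and $c_2=1-\kappa$. By the Cole–Hopf transform,
$$V_n(0,0)=-n^{-2}\log\mathbb E\,e^{-n^2g(W_1)}.$$
The optimal process is the associated Doob transform, so $X_1$ has law $\mu_n$. Apply Theorem 3, with $h$ the real and imaginary parts of $\tau(P(\chi(X)))$. By (20), removing $\chi$ causes an exponentially small error.

**Polynomial potentials.** Put $U_0=U-\frac\kappa2\|\cdot\|^2$. Choose a smooth convex $\psi$ that vanishes on $[-R,R]$ and has $\psi''=1$ outside $[-3R/2,3R/2]$. Define the smooth cost
$$\widetilde U(X)=\tfrac\kappa2\|X\|^2+U_0(\chi(X))+\Lambda\sum_j\operatorname{tr}\psi(X_j).$$
It agrees with $U$ when $\|X\|_\infty\le R$. We claim that it is $\kappa/2$-convex for some $\Lambda$ independent of $n$.

By continuity, it suffices to bound the Hessian when no $X_j$ has eigenvalue $\pm2R$. Let $p_j=1_{[-2R,2R]}(X_j)$. Split a direction as $h=h'+h''$, where $h_j'=p_jh_jp_j$.

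For small $u$, we have $\chi(X+uh')=\chi(X)+uh'$. So the Hessian of $U_0\circ\chi$ is nonnegative on $h'$. That Hessian is uniformly bounded, and hence
$$D^2(U_0\circ\chi)[h,h]\ge-C\|h\|\|h''\|.$$
The divided difference of $\psi'$ is nonnegative, and it is at least $1/7$ when one argument lies outside $[-2R,2R]$. Therefore
$$D^2\widetilde U[h,h]\ge\kappa\|h\|^2-C\|h\|\|h''\|+\tfrac\Lambda7\|h''\|^2\ge\tfrac\kappa2\|h\|^2$$
for large $\Lambda$.

Now (20) applies to both $U$ and $\widetilde U$. Their free energies and polynomial moments differ by exponentially small amounts, so the smooth case completes the proof. ∎
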